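# A Priori Routing in Euclidean Space under Arbitrary Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the *a priori traveling salesman problem*, an order of $n$ customers is fixed in advance, and each day a random subset of them is visited in that order. We study Euclidean instances in which the subset has an arbitrary distribution.

We give an $O(\sqrt{\log n})$-approximation algorithm in every fixed dimension, improving the $O(\log n)$ guarantee of the space-filling curve heuristic. The algorithm never looks at the distribution, and it extends to capacitated vehicle routing. We then show that the exponent $1/2$ is optimal in two senses, already in the plane. First, there are distributions under which every fixed order costs $\Omega(\sqrt{\log n})$ times as much as daily re-optimization. Second, it is NP-hard to approximate the best fixed order within $(\log n)^{1/2-\eta}$, for any constant $\eta>0$.

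## 1 Introduction

A delivery company serves a different set of customers each day. It could compute a new tour every morning, but often prefers to plan one route and skip the customers who are absent. Two questions arise: how much does a fixed route lose, and how well can one be computed?

When customers appear independently, only a constant factor is lost [ST08]. However, demands are often correlated through weather, season or neighborhood. Gørtz, Nagarajan and Saket [GNS12] studied fixed routes under arbitrary distributions in a two-stage model with a recourse tour. They gave a polylogarithmic approximation and, assuming the Unique Games Conjecture, ruled out a constant one. We consider arbitrary distributions in the classical *a priori* model [BJO90, B92], and answer both questions for Euclidean distances.

**A Priori TSP.** We are given a set $V$ of $n$ customers in $\mathbb R^d$ and a distribution $\mathcal D$ on subsets of $V$, called *scenarios*. Customers may share a location. A solution is a linear order $\prec$ on $V$. For $S\subseteq V$, let $\mathrm{cost}(S)$ be the length of the closed tour visiting $S$ in this order, and let $\mathrm{TSP}(S)$ be the length of an optimal tour of $S$. The goal is to minimize $\mathbb E_{S\sim\mathcal D}[\mathrm{cost}(S)]$. The optimum is at least $\mathbb E[\mathrm{TSP}(S)]$.

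**A Priori VRP.** Here there is also a depot and a vehicle of capacity $Q$. Each morning, unsplittable demands $q_v\in[0,Q]$ are drawn from an arbitrary joint distribution. Customers with positive demand must be served in the fixed cyclic order, and the vehicle may return to the depot to reload.

**Our Results, Techniques and Outline.** Our first result is an algorithm.

**Theorem 1.1.** *For every fixed $d$, there is a randomized polynomial-time algorithm that orders any $n$ points $V\subset\mathbb R^d$ so that every $S\subseteq V$ satisfies*
$$\mathbb E[\mathrm{cost}(S)]\le O(\sqrt{\log n})\cdot \mathrm{TSP}(S).$$
*Hence a priori TSP and a priori VRP in $\mathbb R^d$ have $O(\sqrt{\log n})$-approximation algorithms under arbitrary distributions.*

The algorithm (Section 2) interleaves binary digits, as in the usual Z-order, but it does so in a random and very skewed coordinate system. The resulting order sweeps monotonically along every line, except for an $O(\varepsilon)$ fraction of directions. Lines in those directions may lose a constant at each of $\log n$ scales. Nearby parallel stretches of a tour lose a factor $1/\varepsilon$. The traveling salesman theorem of Jones [J90] lets us account for all losses in these two ways, and we set $\varepsilon\approx 1/\sqrt{\log n}$.

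This guarantee is tight up to a constant, even if the order may depend on the distribution.

**Theorem 1.2.** *For every $n$ there are at most $n$ points in the plane, and a distribution on their subsets, such that every order has $\mathbb E[\mathrm{cost}(S)]\ge\Omega(\sqrt{\log n})\cdot\mathbb E[\mathrm{TSP}(S)]$.*

The scenario (Section 3) is a randomly placed, very flat Koch curve. The key observation is that any order must backtrack somewhere on a closed polygon.

Theorem 1.2 leaves open whether one can get close to the *best fixed order*, which may be far better than an oblivious one. Our last result rules this out.

**Theorem 1.3.** *For every constant $\eta>0$, it is NP-hard to approximate a priori TSP in the Euclidean plane within a factor $(\log n)^{1/2-\eta}$. This holds when the distribution is given as an explicit list of scenarios.*

The proof (Section 4) places many customers at each location. In the YES case, a hidden coloring splits them into a few classes, and each class can be swept from left to right. In the NO case, an order that resembles such sweeps must jump many times between two distant curves. Any other order backtracks at many scales.

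Thus, unless P = NP, the approximation threshold of Euclidean a priori TSP is $(\log n)^{1/2\pm o(1)}$ in every fixed dimension $d\ge2$.

**Related Work.** For independent customers, constant approximations are known in all metrics [ST08, BNPV23]. For arbitrary distributions, Schalekamp and Shmoys [SS08] gave an oblivious $O(\log n)$-approximation in general metrics, and no oblivious algorithm does better there [GKSS10]. Van Ee et al. [EIJS18] proved APX-hardness for explicit scenarios in general metrics. We are not aware of an earlier inapproximability result in the plane.

In the plane, the space-filling curve heuristic of Platzman and Bartholdi [PB89] has ratio $O(\log n)$, and this analysis is tight [BG89]. Christodoulou and Sgouritsa [CS17] obtained $O(\log n/\log\log n)$ on the grid, using a generalization of the Z-order. For deterministic orders and worst-case subsets, Hajiaghayi, Kleinberg and Leighton [HKL06] proved a lower bound of $\Omega((\log n/\log\log n)^{1/6})$. Kravaris [K24] proved $\Omega(\sqrt{\log|S|/\log\log|S|})$ for any fixed order of the unit square.

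The idea of collecting backtracks over many scales comes from [BG89, HKL06, K24], as does the dichotomy between backtracks and zig-zags. Our "dips" are a variant of the backtracks in [K24], and our polygon argument is related to the spiral chain used there. The hardness proof also uses Khot's theorem on graph coloring [K01] and the derandomized graph products of [AFWZ95].

## 2 Algorithm for Arbitrary Distributions

In this section we prove Theorem 1.1. Constants may depend on $d$. Customers at the same location are ordered consecutively, so we assume that the points are distinct. Let $h=\lceil\log_2 n\rceil$ and $\varepsilon=1/\lceil\sqrt h\,\rceil$.

> **Algorithm 2.1**
> 1. Choose a uniformly random unit vector $u$, and complete it to an orthonormal basis $u,e_2,\dots,e_d$.
> 2. Define $\phi_1(p)=\langle p,u\rangle/\varepsilon$, and $\phi_i(p)=\langle p,u\rangle/\varepsilon+\langle p,e_i\rangle$ for $2\le i\le d$. Translate $V$ so that these numbers are nonnegative.
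> 3. Interleave the binary digits of $\phi_1(p),\dots,\phi_d(p)$, most significant first. Sort $V$ lexicographically by the resulting strings.

For $k\in\mathbb Z$, a *level-$k$ cell* is a maximal set on which all of $\lfloor2^k\phi_1\rfloor,\dots,\lfloor2^k\phi_d\rfloor$ are constant. The customers in a cell are consecutive in the order.

**Claim 2.1.**

(a) *If $p\prec q$, then $\langle q-p,u\rangle\ge-\varepsilon|q-p|$.*

(b) *A level-$k$ cell has diameter $O(2^{-k})$. Let $m\ge1$. A set of diameter $O(2^{-k})$ whose projection on $u$ has diameter at most $m\varepsilon2^{-k}$ meets $O(m)$ level-$k$ cells.*

**Proof.** If $p\prec q$ then $\phi_i(q)>\phi_i(p)$ for some $i$, which gives (a). Within a cell, $\langle p,u\rangle$ varies by at most $\varepsilon2^{-k}$, and $\langle p,e_i\rangle=\phi_i(p)-\phi_1(p)$ varies by at most $2\cdot2^{-k}$. On the set in (b), $\lfloor2^k\phi_1\rfloor$ takes $O(m)$ values. Once this value is fixed, every other $\lfloor2^k\phi_i\rfloor$ takes $O(1)$ values. ∎

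### 2.1 Flatness of the Optimal Tour

Fix $S\subseteq V$ with diameter $D>0$. Let $\Gamma$ be an optimal tour of $S$, viewed as a polygonal curve, and let $L\ge2D$ be its length.

We use the standard dyadic cubes of $\mathbb R^d$ in the input coordinates, so they do not depend on $u$. For a cube $C$ of side $\ell(C)$, let $3C$ be the concentric cube of three times the side. Define $\beta_C$ as the least number such that $\Gamma\cap3C$ lies within distance $\beta_C\,\ell(C)$ of some line. Note that $\beta_C=O(1)$.

**Theorem 2.2 ([J90] for $d=2$, [O92] in general).** *For every connected set $\Gamma\subset\mathbb R^d$ of finite length $L$, we have $\sum_C\beta_C^2\,\ell(C)=O(L)$, where the sum is over all dyadic cubes.*

Let $\mathcal C$ consist of the dyadic cubes that meet $S$ and have side in $[2^{-h}D,2D)$. There are $O(h)$ such side lengths, and $\Gamma$ meets $O(L/\ell)$ cubes of side $\ell$. Hence
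$$\sum_{C\in\mathcal C}\ell(C)=O(hL).\tag{1}$$

For each $C\in\mathcal C$, fix a line attaining $\beta_C$, independently of $u$. Let $w_C$ be its unit direction, with the sign chosen so that $\langle w_C,u\rangle\ge0$. Call $C$ *critical* if $\langle w_C,u\rangle\le24(\beta_C+\varepsilon)$. Since $u$ is uniform,
$$\Pr[C\text{ is critical}]=O(\beta_C+\varepsilon).\tag{2}$$

**Claim 2.3.** *Let $C\in\mathcal C$ be non-critical. Let $p,q\in\Gamma\cap3C$ satisfy $|q-p|\ge\ell(C)/8$, and let $v=(q-p)/|q-p|$. If $\langle v,u\rangle\ge-\varepsilon$, then $|v-w_C|\le23\beta_C$.*

**Proof.** The component of $v$ orthogonal to $w_C$ has norm at most $16\beta_C$. So $v$ is within $16\sqrt2\,\beta_C\le23\beta_C$ of $w_C$ or of $-w_C$. The second case would give $\langle v,u\rangle\le-\langle w_C,u\rangle+23\beta_C<-\varepsilon$. ∎

Suppose that $C'\in\mathcal C$ and its parent $C\in\mathcal C$ are both non-critical. Since $\Gamma$ is connected and $\ell(C')<2D$, the set $\Gamma\cap3C'$ contains two points at distance $\ell(C')/4=\ell(C)/8$. Orient this chord to have a nonnegative $u$-component, and apply Claim 2.3 in both cubes. This gives
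$$|w_C-w_{C'}|\le23(\beta_C+\beta_{C'}).\tag{3}$$

### 2.2 Analysis

Split $S$ at the first digit on which its strings disagree, and recurse on both parts. This produces a binary tree. Each internal node is an interval $X$ of $S$, split into an earlier part $X^-$ and a later part $X^+$.

Write $f(X)$ and $l(X)$ for the first and last points of $X$. The three *links* of $X$ are the directed segments of the path
$$f(X^-)\to l(X^-)\to f(X^+)\to l(X^+).$$
Choose $p\prec q$ in $X$ with $|q-p|=\operatorname{diam}X$, and let $w_X$ be the unit vector from $p$ to $q$. For a link $e$ of $X$, define $\mathrm{loss}(e)=|e|-\langle e,w_X\rangle$.

The links of $X$ add up, as vectors, to $l(X)-f(X)$. Therefore
$$\sum_{e\text{ link of }X}|e|\;-\;|l(X)-f(X)|\;\le\sum_{e\text{ link of }X}\mathrm{loss}(e).$$
Now sum over all internal nodes. The left side telescopes: the middle links are exactly the edges of the path that visits $S$ in order, and all other terms cancel except $-|l(S)-f(S)|$. Adding the edge that closes the tour gives
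$$\mathrm{cost}(S)\le2D+\sum_e\mathrm{loss}(e).\tag{4}$$

There are fewer than $3n$ links, and $\mathrm{loss}(e)\le2|e|$. So links of length at most $2^{-h}D$ contribute $O(D)$ in total, and we ignore them.

For every other link $e$ of a node $X$, define its *chain* $C_0\subset C_1\subset\dots\subset C_m$. It consists of the dyadic cubes of consecutive sizes that contain the starting point of $e$, with
$$\ell(C_0)/2<|e|\le\ell(C_0),\qquad \ell(C_m)/2<\operatorname{diam}X\le\ell(C_m).$$
All these cubes belong to $\mathcal C$. Both ends of $e$ lie in $3C_0$, and $X\subset3C_m$.

**Lemma 2.4.** *If the chain of $e$ contains a critical cube $C$, then $\mathrm{loss}(e)\le2\ell(C)$. Otherwise $\mathrm{loss}(e)=O\big(\sum_{j}\beta_{C_j}^2\ell(C_j)\big)$.*

**Proof.** The first statement holds because $|e|\le\ell(C)$. For the second, let $v=e/|e|$. By Claim 2.1(a), both $v$ and $w_X$ have $u$-component at least $-\varepsilon$. So Claim 2.3 applies to $v$ in $C_0$ and to $w_X$ in $C_m$. Together with (3), this gives $|v-w_X|\le46\sum_j\beta_{C_j}$. By Cauchy–Schwarz,
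$$\mathrm{loss}(e)=\frac{|e|}2\,|v-w_X|^2\le O(1)\cdot\sum_j\frac{|e|}{\ell(C_j)}\cdot\sum_j\beta_{C_j}^2\ell(C_j).$$
The first sum on the right is at most $2$. ∎

**Lemma 2.5.** *Each $C\in\mathcal C$ lies in the chains of $O(1/\varepsilon)$ links. If $C$ is critical, it lies in the chains of $O((\beta_C+\varepsilon)/\varepsilon)$ links.*

**Proof.** Choose $k$ with $2^{-k}=\Theta(\ell(C))$ such that level-$k$ cells have diameter at most $\ell(C)/2$. The projection of $S\cap3C$ on $u$ has diameter $O((\langle w_C,u\rangle+\beta_C)\,\ell(C))$. By Claim 2.1(b), the number of level-$k$ cells meeting $S\cap3C$ is
$$O\big(1+(\langle w_C,u\rangle+\beta_C)/\varepsilon\big).$$
Let $P$ consist of the first and last points of $S$ in these cells. It suffices to show that $C$ lies in $O(|P|)$ chains.

Suppose that the chain of a link $e$ of $X$ contains $C$. Then both ends of $e$ lie in $3C$, and $\operatorname{diam}X>\ell(C)/2$. So $X$ is not contained in one level-$k$ cell, and each of $X^-$ and $X^+$ is the intersection of $S$ with a union of level-$k$ cells. Hence both ends of $e$ lie in $P$.

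A middle link is determined by its starting point, so at most $|P|$ middle links qualify. Every other link joins the first and last points of a tree node. These nodes form a laminar family of distinct intervals with endpoints in $P$, so there are fewer than $2|P|$ of them. ∎

Combining (4) with the two lemmas,
$$\mathrm{cost}(S)\le O(L)+O\Big(\frac1\varepsilon\sum_{C\in\mathcal C}\beta_C^2\,\ell(C)\Big)+O\Big(\sum_{C\text{ critical}}\frac{\beta_C+\varepsilon}{\varepsilon}\,\ell(C)\Big).$$
Take expectations using (2), and then apply Theorem 2.2 and (1):
$$\mathbb E[\mathrm{cost}(S)]\le O(L)+O\Big(\sum_{C\in\mathcal C}\Big(\frac{\beta_C^2}{\varepsilon}+\varepsilon\Big)\ell(C)\Big)=O\Big(\frac1\varepsilon+\varepsilon h\Big)L=O(\sqrt{\log n})\,L.$$

Randomness was used only in (2), which still holds if $u$ is moved by at most $\varepsilon$. So the basis can be drawn from a fixed list of $O(\varepsilon^{1-d})$ rational orthonormal bases. If the scenarios are listed explicitly, trying all of these bases gives a deterministic algorithm.

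### 2.3 Vehicle Capacities

We use the standard tour partitioning argument [HK85, AG87, B92]. Order $V$ together with the depot $r$ by Algorithm 2.1. Fix the demands, and let $S$ consist of $r$ and the customers with positive demand. The optimal vehicle routing cost for these demands is at least $\mathrm{TSP}(S)$, and at least $\frac2Q\sum_vq_v|v-r|$.

Starting from $r$, lay the demands out in order as consecutive intervals of the real line, beginning at a uniform point of $[0,Q)$. Call $v$ *cut* if its interval contains a multiple of $Q$. This has probability $q_v/Q$. Each run of uncut customers has total demand at most $Q$.

At a cut customer $v$, the vehicle goes to the depot, returns to serve $v$, reloads at the depot, and resumes from $v$. The expected extra cost is $\frac4Q\sum_vq_v|v-r|$, which is at most twice the optimum. This completes the proof of Theorem 1.1.

## 3 Lower Bound for Fixed Routes

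In this section we prove Theorem 1.2. Let $K$ be a large integer, and set $h=K^2$, $\theta=2\pi/K$ and $\rho=1/(3+2\cos\theta)$.

**The curve.** Start with a directed unit segment at the origin, the *leg* of level $0$. Replace each leg by a path of five legs with the same two endpoints. Each new leg is $\rho$ times as long as its parent, and their directions relative to the parent are $0,\theta,0,-\theta,0$. Do this $h$ times.

Level $j$ has $5^j$ legs of length $\ell_j=\rho^j$. Their total length is at least $1$ and at most $(1-\theta^2/5)^{-h}=O(1)$. The first and last child of a leg are parallel to it, so consecutive legs of any level turn by exactly $\pm\theta$.

For a leg $e$, let $S(e)$ be the set of starting points of its level-$h$ descendants. Let $S_0$ be this set for the initial segment.

**Claim 3.1.** *If $e,e'$ are distinct non-adjacent legs of level $j$, then $S(e)$ and $S(e')$ are at distance at least $\ell_j/2$.*

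**Proof.** The descendants of a level-$i$ leg stay within $\theta\ell_i(\rho+\rho^2+\cdots)\le\theta\ell_i$ of it. Let $i\le j$ be the first level at which the ancestors of $e$ and $e'$ are distinct and non-adjacent. These ancestors lie in a run of ten consecutive legs, whose directions differ by at most $9\theta$. So their distance is at least $\ell_i\cos9\theta$. Subtracting $2\theta\ell_i$ leaves at least $\ell_j/2$. ∎

**The distribution.** Let $G_R$ be the set of orientation-preserving rigid motions $g$ with $|g(0)|\le R$. We use the measure (rotation angle) × (translation), which is invariant under composition on the right.

Choose $g$ uniformly from $G_{2K}$. The scenario $S$ is $g(S_0)$, rounded to a grid of spacing $\ell_h/10$. Rounding is injective on $g(S_0)$, and $\mathrm{TSP}(S)=O(1)$. The customers are the grid points within distance $2K+2$ of the origin, so $n=2^{O(K^2)}$.

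Fix any order. Let $e$ be the third child of some leg, and let $e^-,e^+$ be its neighbors. Call $e$ a *dip* if the earliest point of $S$ coming from $S(e^-)\cup S(e)\cup S(e^+)$ comes from $S(e)$. That point is the *witness* of the dip.

**Lemma 3.2.** *Every third child $e$ is a dip with probability at least $1/(4K)$.*

**Proof.** The legs $e^-,e,e^+$ are consecutive sides of a regular $K$-gon. Let $\sigma$ be the rotation that maps each side of this polygon to the next. Then $S(e^\pm)=\sigma^{\pm1}S(e)$. The polygon has circumradius at most $K/16$, so $|\sigma^i(0)|\le K$ for all $i$.

Take any $g\in G_K$. All the motions $g\sigma^i$ lie in $G_{2K}$. Among the $K$ rounded sets $g\sigma^iS(e)$, one contains the earliest point of their union. For that $i$, the leg $e$ is a dip under the motion $g\sigma^i$.

By invariance, the motions in $G_{2K}$ that make $e$ a dip have measure at least $1/K$ times that of $G_K$. Finally, $G_K$ has one quarter of the measure of $G_{2K}$. ∎

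The expected total length of all dips is therefore at least
$$\sum_{j=1}^h\frac{5^{j-1}\ell_j}{4K}\ge\frac h{20K}=\frac K{20}.$$

Let $p$ be the witness of a level-$j$ dip, and suppose that $p$ is not the first point of $S$. Its predecessor in $S$ comes from none of the three legs. By Claim 3.1, the tour edge entering $p$ has length at least $\ell_j/4$, even after rounding.

A point witnesses at most one dip per level. So the dips witnessed by $p$ have total length at most $8$ times the length of this edge. The first point of $S$ witnesses dips of total length at most $1$. Hence
$$\mathbb E[\mathrm{cost}(S)]\ge(K/20-1)/8=\Omega(\sqrt{\log n}),$$
which proves Theorem 1.2.

## 4 Hardness of Approximation

In this section we prove Theorem 1.3. The distribution of Section 3 cannot be used, because it is bad for *every* order and so leaves no room for a YES case. We replace it by curves that are graphs of functions, on which a left-to-right sweep is optimal. We then show that an order which does well on these curves must interleave pairs of distant curves.

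### 4.1 Test Curves

Let $K$ be a large integer, $h=K^2$ and $b=22$. We use the following parameters.

- $T=2^\kappa$ is the power of two with $K\le T<2K$.
- $N=b^m/4$, where $m$ is least such that $N\ge7K\ln K$.
- $\lambda=m+\kappa+1$. Thus $N=O(K\log K)$ and $\lambda=O(\log K)$.
- $c(\nu)=\cosh(\nu/K)$. Note that $c(\nu)\le K^{O(1)}$ for $|\nu|\le3N$.
- $g:\mathbb Z\to\frac1K\mathbb Z$ is an odd function with $|g(\nu)-\sinh(\nu/K)|\le1/K$.

Let $\xi_1,\dots,\xi_b$ be the word
$$0,0,0,1,1,0,1,2,1,0,0$$
followed by its negative. We use four of its properties:

- Its letters are symmetric about $0$.
- $\xi_1=\xi_2=\xi_b=0$.
- Consecutive letters differ by at most $1$.
- Every pair in $\{-1,0,1\}^2$ occurs as two consecutive differences.

**Arcs.** A *$(0,\nu)$-arc* is a single step $(1,g(\nu))$. An *$(i,\nu)$-arc* is the concatenation of its $b$ *children*, which are the $(i-1,\nu+\xi_a)$-arcs for $a=1,\dots,b$. We call $i$ the *height*, $\nu$ the *tilt*, and $b^ic(\nu)$ the *weight* of the arc. An arc of tilt $0$ is *flat*.

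Once its starting point is given, an arc is the graph of a function. We identify it with the set of starting points of its steps. Its endpoints differ by a vector $(b^i,Y_i(\nu))$.

**Claim 4.1.** *The following hold for an $(i,\nu)$-arc with $i\le h$.*

(a) *We have $Y_i(-\nu)=-Y_i(\nu)$ and $|Y_i(\nu)/b^i-\gamma^i\sinh(\nu/K)|\le1/K$, for a number $\gamma\ge1$ with $\gamma^h=O(1)$. The length of the arc is $O(b^ic(\nu))$, and so is the total weight of its sub-arcs of any one height. The arc stays within vertical distance $O(b^ic(\nu)/K)$ of its chord.*

(b) *Adjacent sub-arcs of equal height have tilts differing by at most $1$. If they are $D$ positions apart, their tilts differ by $O(1+\log D)$.*

(c) *Let $\sigma$ be a sub-arc of height $j$ and tilt $\mu$, with $|\mu|\le2N$. Every point of $\sigma$ is at distance $\Omega(b^jc(\mu))$ from every point of the arc outside $\sigma$ and its two neighbors.*

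**Proof.** (a) Let $\gamma$ be the average of $\cosh(\xi_a/K)$, so $\gamma=1+O(1/K^2)$. A random step of the arc has tilt $\nu+X$, where $X$ is a sum of $i$ independent random letters. By symmetry of the letters,
$$\mathbb E\sinh\frac{\nu+X}K=\gamma^i\sinh\frac\nu K\qquad\text{and}\qquad\mathbb E\,c(\nu+X)=\gamma^ic(\nu).$$
Together with the oddness of $g$, this gives all statements but the last. The chord slopes of an arc and its children differ by $O(c(\nu)/K)$. Summing the resulting deviations over all heights gives a geometric series, which proves the last statement.

(b) The first statement follows by induction from $\xi_1=\xi_b=0$. For the second, the ancestors $\lceil\log_bD\rceil$ heights up are equal or adjacent, and each height changes a tilt by at most $2$.

(c) Let the other point lie in a height-$j$ sub-arc that is $D\ge2$ positions from $\sigma$. If $D>c(\mu)$, the horizontal distance is at least $b^jc(\mu)/2$.

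Otherwise $2\le D\le c(\mu)\le K^{O(1)}$. By (b), all sub-arcs from $\sigma$ to that point have tilt $\mu\pm O(\log K)$. Since $c(\mu)\ge2$, their chord slopes have the same sign and magnitude at least $c(\mu)/2$. At least one whole sub-arc lies between the two points, and deviations from chords are $O(b^jc(\mu)/K)$. So the vertical distance is $\Omega(b^jc(\mu))$. ∎

By (b), sub-arcs of equal height that are at most $h$ positions apart have weights within a factor $2$.

For $a=1,\dots,4$, let
$$\Lambda_a=\{(x,y)\in\mathbb Z\times\tfrac1K\mathbb Z:\ |x|,|y|\le aR\}.$$
Here $R=b^hK^{O(1)}$ is large enough to bound the diameter of every configuration below. Thus $|\Lambda_4|=2^{O(K^2)}$. We use two kinds of random test sets in $\Lambda_4$.

**Single curves.** Choose an integer $\nu_0\in[-3N,3N]$ and a point $z\in\Lambda_3$ uniformly. Let $F$ be the $(h,\nu_0)$-arc starting at $z$. Write $\mathrm{wt}(F)=b^hc(\nu_0)$ for its weight.

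**Pairs of curves.** Choose $i\in\{0,\dots,h-\lambda\}$ and $z\in\Lambda_1$ uniformly. Let $A$ be the flat arc of height $i+\lambda$ starting at $z$. Let
$$B=A+(2Nb^i,H_i),\qquad\text{where}\quad H_i=\sum_{\nu=1}^NY_i(\nu)+\sum_{\nu=1}^{N-1}Y_i(\nu).$$
We have $H_i\ge Y_i(N)=\Omega(b^iK^7)$. The length of $A$ is $O(b^{i+\lambda})=O(b^iK^6)$. So $A$ and $B$ have length at most $H_i/10$, their distance is at least $H_i/2$, and $A\cup B$ has diameter at most $2H_i$.

An order *mixes* $(A,B)$ if it has $T/2$ disjoint intervals, each containing a point of $A$ and a point of $B$.

**Lemma 4.2.** *Every order on $\Lambda_4$ satisfies at least one of the following.*

(i) $\mathbb E[\mathrm{cost}(F)/\mathrm{wt}(F)]=\Omega(K/\log^2K)$.

(ii) *It mixes the random pair $(A,B)$ with probability at least $9/10$.*

To prove this, fix an order, and let $\min\sigma$ denote the earliest point of an arc $\sigma$. Consider three concatenated arcs $\sigma^-,\sigma,\sigma^+$ of equal height. We call $\sigma$ a *dip* if $\min\sigma$ is the earliest of the three minima, and a *peak* if it is the latest. In either case, $\sigma$ and the triple are called a *turn*.

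A *type* is a triple of tilts $\tau=(\nu_1,\nu_2,\nu_3)$ with $|\nu_2|\le N$ and consecutive differences at most $1$. For $0\le j<h$, define
$$q_j(\tau)=\frac{\#\{z\in\Lambda_2:\text{ the height-}j\text{ triple of type }\tau\text{ starting at }z\text{ is a turn}\}}{|\Lambda_1|},$$
and let $q_j=\sum_\tau q_j(\tau)$.

**Lemma 4.3.** $\mathbb E[\mathrm{cost}(F)/\mathrm{wt}(F)]\ge\Omega\big(\frac1N\sum_jq_j\big)-O(1)$.

**Proof.** Fix $F$. We first bound the total weight of its turns.

*Dips.* Let $\sigma$ be a dip whose tilt is at most $2N$ in absolute value, and let $p=\min\sigma$. If $p$ is not the first point of $F$, its predecessor lies outside $\sigma^-\cup\sigma\cup\sigma^+$. By Claim 4.1(c), the edge entering $p$ is at least a constant times the weight of $\sigma$. The weights of the sub-arcs containing $p$ at least double from one height to the next. Hence these dips, over all heights, have total weight $O(\mathrm{cost}(F)+\mathrm{wt}(F))$. The second term accounts for the first point of $F$.

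*Peaks.* At each height, dips and peaks alternate. Consider a peak whose tilt is at most $N$ in absolute value. There are three cases.

1. The next turn to its right is at most $h$ positions away. That turn is a dip of comparable weight and has been counted above. Each dip is charged only once.
2. The next $h$ sub-arcs exist and contain no turn. These blocks of $h$ sub-arcs are disjoint. By Claim 4.1(a), such peaks have total weight $O(\mathrm{wt}(F)/h)$ per height.
3. It is the last turn of its height $j$ and lies within $h$ positions of the right end. The rightmost sub-arc has tilt $\nu_0$, so this peak has weight $O(b^jc(\nu_0))$.

Thus all turns with tilt in $[-N,N]$ have total weight $O(\mathrm{cost}(F)+\mathrm{wt}(F))$.

We now bound this weight from below in expectation. Fix $j<h$ and a type $\tau$. Choose $a$ such that $\xi_{a-1},\xi_a,\xi_{a+1}$ have the same consecutive differences as $\tau$. Every arc of height $j+1$ and tilt $\nu_2-\xi_a$ then has three consecutive children of type $\tau$.

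There are $b^{h-j-1}$ sub-arcs of height $j+1$. Each has tilt $\nu_0+X$, where $X$ depends only on its position. Over a random position, $X$ has mean $0$ and variance at most $4K^2$. So at least three quarters of the positions have $|X|\le4K$.

Fix such a position. With probability $1/(6N+1)$ we have $\nu_0=\nu_2-\xi_a-X$, and in that case $c(\nu_2)=\Omega(c(\nu_0))$. Given this event, the triple starts at any prescribed point of $\Lambda_2$ with probability $1/|\Lambda_3|$. So it is a turn with probability $\Omega(q_j(\tau))$. Its middle arc has weight $\Omega(b^{j-h})\,\mathrm{wt}(F)$.

Summing over positions, turns of height $j$ and type $\tau$ contribute $\Omega(q_j(\tau)/N)$ to the expectation of their weight divided by $\mathrm{wt}(F)$. Summing over $j$ and $\tau$ proves the lemma. ∎

**Lemma 4.4.** *For fixed $i$ and random $z$, the order fails to mix $(A,B)$ with probability $O\big(\sum_{j=i}^{i+\lambda-1}q_j\big)$.*

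**Proof.** Starting from $A$, descend $\kappa+1$ times to a first or second child. This gives $2T$ flat arcs of height $i+m$, all starting at the same vertical coordinate. Call the leftmost height-$i$ sub-arc of each of them a *station*. The stations are flat. From left to right they form $T$ consecutive pairs $(\sigma,\sigma')$, where
$$\sigma'=\sigma+(b^{i+m},0)=\sigma+(4Nb^i,0).$$

The *bridge* of such a pair is the concatenation of height-$i$ arcs that begins with $\sigma$ and has tilts
$$0,1,\dots,N,\;N-1,\dots,0,-1,\dots,-N,\;-N+1,\dots,0.$$
Since $Y_i$ is odd, its last arc is exactly $\sigma'$. Its middle arc is $\sigma+(2Nb^i,H_i)$, which is contained in $B$.

For the analysis, extend $A$ on both sides by copies of itself. For a station $\sigma$ and $i\le j<i+\lambda$, let $\sigma_j$ be its ancestor of height $j$. The *window* of $\sigma_j$ consists of the height-$j$ arcs within $2b$ positions of it.

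Call a pair *good* if its bridge contains no turn, and neither station has a turn in any of its windows. The bridge uses each type at most once. Each window has $O(1)$ arcs, all with tilt $O(\lambda)$ in absolute value. So a pair fails to be good with probability $O(\sum_{j=i}^{i+\lambda-1}q_j)$. By Markov's inequality, it suffices to show that $T/2$ good pairs force mixing.

Let $\sigma$ be a station of a good pair. In each of its windows, the minima are monotone. Suppose that they increase from left to right at height $i$. Write $\sigma_j^+$ for the right neighbor of $\sigma_j$. We claim that for every $j$ with $i\le j<i+\lambda$, the minima increase in the window of $\sigma_j$, and
$$\min\sigma\prec\min\sigma_j^+.$$

This holds for $j=i$. Assume it for $j$. The window of $\sigma_j$ contains all children of $\sigma_{j+1}$ and of $\sigma_{j+1}^+$. So each of these two arcs attains its minimum in its first child. It follows that $\min\sigma_{j+1}\prec\min\sigma_{j+1}^+$ and $\min\sigma_j^+\preceq\min\sigma_{j+1}^+$. This proves the claim for $j+1$.

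Every point of $A$ to the right of $\sigma$ lies in a right sibling of some $\sigma_j$. By the claim, it comes after $\min\sigma$ in the order. Symmetrically, if the minima decrease at height $i$, then they decrease at all heights, and $\min\sigma$ precedes every point of $A$ to the left of $\sigma$.

The top windows of all stations contain the first two children of $A$. So all stations of good pairs have the same orientation, and their minima are monotone in their positions. In particular, the order intervals between $\min\sigma$ and $\min\sigma'$ are disjoint for different good pairs.

Finally, the minima are monotone along the bridge of a good pair. So its interval contains the minimum of the bridge's middle arc, which is a point of $B$. ∎

**Proof of Lemma 4.2.** Average Lemma 4.4 over $i$. The probability of not mixing is $O\big(\frac\lambda h\sum_jq_j\big)$. If (ii) fails, then $\sum_jq_j=\Omega(h/\lambda)$. Lemma 4.3 now gives
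$$\mathbb E[\mathrm{cost}(F)/\mathrm{wt}(F)]\ge\Omega\big(h/(\lambda N)\big)-O(1)=\Omega(K/\log^2K).\qquad∎$$

### 4.2 Hardness Reduction

We start from the following theorem of Khot [K01], in the form used by Mastrolilli and Svensson [MS11].

**Theorem 4.5 ([K01]).** *For every sufficiently large constant $\chi$, let $M=\chi^{(\log\chi)/25}$. There is a constant $\Delta$ such that, given a graph $G$ of maximum degree at most $\Delta$, it is NP-hard to distinguish between the following cases.*

YES CASE: *$G$ is $\chi$-colorable.*

NO CASE: *Every independent set contains at most a $1/M$ fraction of the vertices.*

Given $\eta>0$, choose $\chi$ so that $M\ge9$ and $\chi\le M^{\eta/2}$. Let $G$ have $|G|$ vertices and at least one edge. Set
$$K=\lfloor\sqrt{\log|G|}\rfloor,\qquad\delta=\frac1{4T}.$$
Let $r$ be the least integer with $(3/M)^{r-1}<\delta/2$. Then $r=O(\log K)$ and $M^{r-2}\le(8T)^2$. Hence $\chi^r=O(K^\eta)$.

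**Labels.** On the vertex set of $G$, construct a regular expander of constant degree whose nontrivial normalized eigenvalues have absolute value at most $1/M$ (see, e.g., [A21]). Let $W$ be the set of walks $w=(w_1,\dots,w_r)$ in this expander. We call its elements *labels*. There are $|G|K^{O(1)}$ of them.

**Random label sets.** Choose an index $a\in\{1,\dots,r\}$ and an edge $xy$ of $G$ uniformly. Let $s=2r/\delta$. Let $U$ consist of $s$ independent uniform labels with $w_a=x$. Let $U'$ consist of $s$ independent uniform labels with $w_a=y$.

**Customers.** The customer set is $V=W\times\Lambda_4$, and customer $(w,z)$ is located at $z$.

**Scenarios.** There are two kinds.

1. The set $\{w\}\times F$, for a uniform label $w$ and a random single curve $F$.
2. The set $(U\times A)\cup(U'\times B)$, for random $(U,U')$ and an independent random pair $(A,B)$.

The objective is
$$\Phi=\mathbb E\left[\frac{\mathrm{cost}(\{w\}\times F)}{\mathrm{wt}(F)}\right]+\mathbb E\left[\frac{\mathrm{cost}((U\times A)\cup(U'\times B))}{H_i}\right].$$
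Replace each $\mathrm{wt}(F)$ by an integer within a factor $2$ of it. Then $\Phi$ is a fixed positive multiple of the expected cost under an explicit rational distribution.

Given $a$ and $xy$, there are $K^{O(s)}=2^{O(K\log^2K)}$ outcomes for $(U,U')$. So the instance has $|G|\cdot2^{O(K^2)}$ customers and scenarios, and it can be built in polynomial time. In particular, $K=\Theta(\sqrt{\log n})$. If distinct locations are desired, move each customer by at most $1/n^2$. This changes $\Phi$ by $o(1)$.

### 4.3 Analysis

**YES Case.** Fix a proper $\chi$-coloring of $G$. Give label $w$ the vector of colors of $w_1,\dots,w_r$. Sort the customers first by this color vector, and then by horizontal coordinate.

A scenario of the first kind is visited from left to right. It costs $O(\mathrm{wt}(F))$.

In a scenario of the second kind, every label in $U$ differs from every label in $U'$ in the color of coordinate $a$. So each color class present lies entirely on $A$ or entirely on $B$. It is swept at cost at most $H_i$, and moving to the next class costs at most $2H_i$. Hence
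$$\Phi=O(\chi^r)=O(K^\eta).$$

**NO Case.** We first show that $U$ and $U'$ cannot be separated by any large set of labels.

**Lemma 4.6.** *If $I\subseteq W$ has density at least $\delta$, then both $U$ and $U'$ meet $I$ with probability $\Omega(1/r)$.*

**Proof.** For each index $a$, let $P_a$ be the set of vertices $x$ with $\Pr[w\in I\mid w_a=x]\ge\delta/(2r)$. The labels in $I$ that have $w_a\notin P_a$ for some $a$ have density at most $\delta/2$. Hence
$$\Pr[w_a\in P_a\text{ for all }a]\ge\delta/2.$$

Suppose that every $P_a$ has density at most $2/M$. The walk matrix is the averaging operator plus an operator of norm at most $1/M$. So its restriction to rows $P_a$ and columns $P_{a+1}$ has norm at most $3/M$. The probability above is then at most $(3/M)^{r-1}<\delta/2$, a contradiction.

Thus some $P_a$ has density greater than $2/M$. Deleting one endpoint of each edge of $G$ inside $P_a$ leaves an independent set. So $P_a$ spans at least $|G|/M$ edges, which is at least a $2/(M\Delta)$ fraction of all edges. For this $a$ and any such edge, $U$ and $U'$ independently meet $I$ with probability at least $1-1/e$ each. ∎

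Fix any order on $V$. Each label $w$ induces an order $\prec_w$ on $\Lambda_4$, by restriction to $\{w\}\times\Lambda_4$.

**Lemma 4.7.** *Fix $(A,B)$, and suppose that $\prec_w$ mixes it for at least half of the labels $w$. Then*
$$\mathbb E_{U,U'}\big[\mathrm{cost}((U\times A)\cup(U'\times B))\big]=\Omega(TH_i/r).$$

**Proof.** For an interval $J$ of the order on $V$, let $I(J)$ be the set of labels $w$ such that $J$ meets both $\{w\}\times A$ and $\{w\}\times B$. Scan the order from its beginning, and close the current block $J$ as soon as $I(J)$ has density at least $\delta$.

Adding one customer adds at most one label to $I(J)$. So for every block, including a final unclosed one, $I(J)$ has density at most $\delta+1/|W|\le2\delta$.

Suppose that there are at most $T/2$ blocks. Their boundaries cannot split all $T/2$ disjoint intervals of a mixing label. So every mixing label lies in some $I(J)$. This gives $(T/2)\cdot2\delta\ge1/2$, which is false. Hence there are at least $T/2$ closed blocks.

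By Lemma 4.6, each closed block contains both a customer of $U\times A$ and a customer of $U'\times B$ with probability $\Omega(1/r)$. When this happens, the scenario's tour has an edge between $A$ and $B$ with both ends in that block. These edges are distinct for different blocks, and each has length at least $H_i/2$. ∎

Now apply Lemma 4.2 to every order $\prec_w$. If at least a tenth of the labels satisfy (i), the first term of $\Phi$ is $\Omega(K/\log^2K)$.

Otherwise, $\prec_w$ mixes $(A,B)$ with probability at least $0.81$ over the choice of both $w$ and $(A,B)$. So with probability at least $0.6$ over $(A,B)$, at least half of the labels mix it. By Lemma 4.7, the second term of $\Phi$ is $\Omega(T/r)=\Omega(K/\log K)$.

In both cases, $\Phi=\Omega(K/\log^2K)$.

**Hardness Factor.** The ratio between the NO and YES cases is $\Omega(K^{1-\eta}/\log^2K)$. Since $K=\Theta(\sqrt{\log n})$, this exceeds $(\log n)^{1/2-\eta}$ for all large $n$. This proves Theorem 1.3.
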